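# Wigner measures in convex domains with rough walls: diffuse reflection and equipartition of energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation, with Dirichlet or Neumann condition, in a convex domain whose wall carries a stationary random roughness. The height and the correlation length of the roughness are of the order of the wavelength, and its slope is not assumed small. We prove that the high frequency energy density follows a random billiard, whose reflection law is given by a half-space problem. We then show that every non-flat roughness scatters into almost every direction at almost every frequency. Consequently the limiting energy density becomes uniform and isotropic at large times, and almost all eigenmodes are equidistributed. The results apply to all convex polytopes and to all analytic convex domains of positive curvature, including the cube and the ball.

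## 1. Introduction

We consider the high frequency limit of the mixed problem

$$\partial_t^2u_\varepsilon-\Delta u_\varepsilon=0\ \text{ in }\mathbb R_+\times\Omega_\varepsilon,\qquad Bu_\varepsilon=0\ \text{ on }\partial\Omega_\varepsilon,\qquad (u_\varepsilon,\partial_tu_\varepsilon)|_{t=0}=(u^I_\varepsilon,v^I_\varepsilon),\tag{1.1}$$

where $B$ is the Dirichlet or the Neumann condition and the wall is rough at the scale $\varepsilon$ of the wavelength. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, open and convex, and let $\pi$ be the nearest point projection onto $\overline\Omega$. We take

$$\Omega_\varepsilon=\{x:\ \operatorname{dist}(x,\Omega)<\varepsilon f(\pi(x)/\varepsilon)\},\tag{1.2}$$

where, for some constant $L$ of arbitrary size,

**(H1)** $f:\mathbb R^n\to[1,L]$ is a stationary random field with $L$-Lipschitz realizations, and its restrictions to two sets at distance greater than $L$ are independent.

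Let $\Gamma$ be the set of points near which $\partial\Omega$ is $C^\infty$. A billiard trajectory of $\Omega$ is *regular* if, for positive times, it meets $\partial\Omega$ only on $\Gamma$, and finitely often in bounded time. We exclude perfect focusing of the wall onto itself:

**(H2)** $\Gamma$ has full measure in $\partial\Omega$. For all $x,x'\in\Gamma$ and almost every inward direction at $x$, the trajectory issued from $x$ is regular and does not hit $x'$ at any positive time.

This holds for every convex polytope and every real analytic convex domain of positive curvature (Section 4.3).

The Wigner transform of a vector valued function $W$ is

$$w_\varepsilon[W](x,\xi)=(2\pi)^{-n}\int e^{-iy\cdot\xi}\,W(x+\tfrac\varepsilon2y)\,W^*(x-\tfrac\varepsilon2y)\,dy,$$

and its limits are the Wigner measures [GMMP]. With $W=(\partial_tu_\varepsilon,-\nabla u_\varepsilon)$ extended by zero, the microlocal energy density is $\mathcal E_\varepsilon(t)=\frac12\operatorname{Tr}w_\varepsilon[W(t)]$. We study it on $\mathring T^*\Omega=\Omega\times(\mathbb R^n\setminus\{0\})$. Put $v^\pm=\frac12(v^I_\varepsilon\mp i|D|u^I_\varepsilon)$. General initial data are subject to the following hypotheses.

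**(H3)** The data are deterministic and supported in a fixed compact subset of $\Omega$. The family $W(0)$ is bounded in $L^2$ and $\varepsilon$-oscillatory, and its Wigner measures do not charge $\{\xi=0\}$. The families $v^+$ and $\overline{v^-}$ have Wigner measures $\mu^+$ and $\mu^-$.

**(H4)** The trajectory of $\mu^\pm$-almost every point is regular.

For convergence in probability, we also ask that the data do not focus on a point of the wall.

**(H5)** For each $x\in\Gamma$ there is a Lebesgue null set of directions which contains the directions of arrival at $x$ of $\mu^\pm$-almost every trajectory.

Atomic measures and absolutely continuous measures satisfy (H5).

When the wall is smooth, the limit of $\mathcal E_\varepsilon(t)$ is transported by the specular billiard flow. Results of this kind are due to Gérard and Leichtnam [GL], Burq [Bu] and Miller [Mi], and to Burq, Dehman and Le Rousseau [BDL] for $C^2$ walls. Akian, Alexandre and Bougacha [AAB] obtained the transport in convex domains by computing the Wigner measure of an explicit asymptotic solution. Their paper is our starting point.

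Energy methods in acoustics and structural dynamics rest on two different postulates [Ku]. Walls reflect diffusely, and the field in a closed cavity becomes *diffuse*, that is, uniform and isotropic. Billiards with a prescribed random reflection law have been studied in detail, see [CPSV]. The difficulty is to obtain such a law from the wave equation. Following the formal transport theory of [RPK], Bal, Keller, Papanicolaou and Ryzhik [BKPR] derived one for weak roughness by a Born expansion. Gomez and Sølna [GS] analyse a single rough interface in the paraxial scaling, and Messaoudi, Cottereau and Gomez [MCG] a random medium with a flat boundary. The rigorous kinetic limits of Erdős and Yau [EY] and of Lukkarinen and Spohn [LS] concern weak disorder in the whole space.

In (1.1) the disorder is not weak, the wave returns repeatedly to the same realization of the wall, and no energy is lost. We derive both postulates in this setting. To our knowledge they had not been derived for a closed cavity.

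The limit is a *random billiard*. A particle at $(x,\xi)$ moves with velocity $\xi/|\xi|$. Suppose that it reaches $x\in\Gamma$ with $|\xi|=\tau$ and tangential component $k$. It is re-emitted with the same $\tau$ and a tangential component drawn from a probability $R(x,\tau,k;dk')$, defined in (2.4) below. This probability is the sum of a specular atom at $k'=k$ and an absolutely continuous diffuse part. The process is *well defined* if, almost surely, it makes finitely many reflections in bounded time and $R$ exists at each of them. We write $\mu P_t$ for its distribution at time $t$ when it starts from $\mu$. We also set $P_ta(Z)=\int a\,d(\delta_ZP_t)$ and $\iota(x,\xi)=(x,-\xi)$.

For $Z=(y,\eta)$ in a compact set $\mathcal C\subset\mathring T^*\Omega$, let $\mathcal E^Z_\varepsilon$ be the energy density for the Gaussian beam data

$$u^I_\varepsilon=i\varepsilon|\eta|^{-1}\chi\varphi_Z,\qquad v^I_\varepsilon=\chi\varphi_Z,\qquad \varphi_Z(x)=(\pi\varepsilon)^{-n/4}e^{i\eta\cdot(x-y)/\varepsilon-|x-y|^2/(2\varepsilon)}.\tag{1.3}$$

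Here $\chi\in C_c^\infty(\Omega,[0,1])$ equals 1 near the projection of $\mathcal C$.

**Theorem 1.1.** *Assume (H1) and (H2). Let $t\ge0$ and $a\in C_c^\infty(\mathring T^*\Omega)$.*

*(a) Take the Dirichlet condition and $\Gamma=\partial\Omega$, and assume (H3) and (H4). The random billiards issued from $\mu^\pm$ are well defined, and*
$$\mathbb E\langle\mathcal E_\varepsilon(t),a\rangle\longrightarrow\int a\,d(\mu^+P_t)+\int a\circ\iota\,d(\mu^-P_t).$$
*Under (H5), $\langle\mathcal E_\varepsilon(t),a\rangle$ converges to the same limit in probability.*

*(b) Take either boundary condition. The random billiard issued from $Z$ is well defined for almost every $Z$, and*
$$\int_{\mathcal C}\mathbb E\big|\langle\mathcal E^Z_\varepsilon(t),a\rangle-P_ta(Z)\big|\,dZ\longrightarrow0 .$$

Let $\bar a(\tau)$ be the mean of $a$ over $\Omega\times\{|\xi|=\tau\}$. Let $(u_j)$ be an orthonormal basis of eigenfunctions in $\Omega_\varepsilon$, with $-\Delta u_j=\omega_j^2u_j$.

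**Theorem 1.2.** *Assume (H1) and (H2), and that $f(0)$ is not almost surely constant. Take either boundary condition.*

*(a) The diffuse part of $R$ has a positive density for almost every $(x,\tau,k,k')$ with $|k|,|k'|<\tau$.*

*(b) Let $\mu$ be finite and absolutely continuous. As $t\to\infty$, $\mu P_t$ converges in total variation to the measure which is uniform in $x$ and in $\xi/|\xi|$ and has the same distribution of $|\xi|$. Moreover*
$$\lim_{t\to\infty}\lim_{\varepsilon\to0}\int_{\mathcal C}\mathbb E\big|\langle\mathcal E^Z_\varepsilon(t),a\rangle-\bar a(|\eta|)\big|\,dZ=0 .$$

*(c) For $0<\tau_1<\tau_2$, the number of $j$ with $\tau_1\le\varepsilon\omega_j\le\tau_2$ is of order $\varepsilon^{-n}$, and*
$$\varepsilon^n\,\mathbb E\sum_{\tau_1\le\varepsilon\omega_j\le\tau_2}\big|\langle w_\varepsilon[u_j],a\rangle-\bar a(\varepsilon\omega_j)\big|^2\longrightarrow0 .$$

The quantum ergodicity theorems of [GL, ZZ] require an ergodic billiard, whereas (c) covers the roughened cube and ball. Ergodicity of the modes of rough billiards was predicted in the physics literature [FS]. Chatterjee and Galkowski [CG] obtain equidistribution by small perturbations of the operator rather than of the wall.

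We obtain no rate of convergence. For lossless Neumann walls and for domains with edges, we treat almost all beams rather than all data. With an absorbing lining, however weak, all data satisfying (H3) and (H4) are covered in these cases too (Remark 3.5).

The proof first makes the rough layer slightly absorbing. The half-space problem is then coercive, and its solution can be approximated by local functions of $f$. This gives an asymptotic solution which is a polynomial in local random variables. Hypothesis (H2) makes the wave arriving at a point almost independent of the roughness there. A bound on the energy in the layer then removes the absorption, and also yields the existence of $R$. Positivity of $R$ comes from analyticity in the frequency. We borrow stationary correctors from homogenization [PV], the variational setting and the normal multiplier from Chandler-Wilde and Monk [CM], and the idea of stopping an expansion at its first recollision from [EY].

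Section 2 contains the half-space problem and the asymptotic solution. Wigner measures are computed in Section 3, where the theorems are proved. The layer estimates, the positivity of $R$ and the examples for (H2) are in the Appendix.

We end with some notation. The inner unit normal on $\Gamma$ is $\nu$, and $\Pi_x$ is the projection on $T_x\Gamma$. The signed distance to $\partial\Omega$, positive inside, is $\rho$. The rough layer is $S_\varepsilon=\Omega_\varepsilon\setminus\overline\Omega$. We write (1.1) as
$$\partial_tW+\mathcal AW=0,\qquad \mathcal A(p,V)=(\operatorname{div}V,\nabla p).$$
The operator $\mathcal A$ is skew-adjoint on $H^1_0\times H(\operatorname{div})$ in the Dirichlet case and on $H^1\times H_0(\operatorname{div})$ in the Neumann case. The *constrained component* is $p$ in the first case and $V$ in the second. With $\mathbf e(\xi)=(1,\xi/|\xi|)$, the field $\mathbf e(D)e^{-it|D|}v$ is a free solution. Finally, $\operatorname{Op}$ denotes semiclassical quantization at scale $\varepsilon$.

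## 2. The half-space problem and construction of the asymptotic solution

### 2.1 Plane waves on a rough half-space

Let $X$ be the compact space of $L$-Lipschitz maps $\mathbb R^n\to[1,L]$, equipped with the law of $f$, and let $\mathcal H=L^2(X)$. Translations define a strongly continuous unitary group $e^{iy\cdot\mathsf D}m(f)=m(f(\cdot+y))$. A function on $X$ is *local* if it is bounded, measurable, and depends only on the restriction of $f$ to a bounded set. We write $\tilde m=m-\mathbb Em$.

An *incidence* is a triple $(x,\tau,k)$ with $x\in\Gamma$, $k\in T_x\Gamma$ and $|k|<\tau$. Fix one, and put $K=k+\Pi_x\mathsf D$. Every $m\in\mathcal H$ has a spectral density $\mathfrak s_m$ such that

$$\langle c(K)m,m\rangle=c(k)|\mathbb Em|^2+\int_{T_x\Gamma}c(k')\,\mathfrak s_m(k')\,dk'.\tag{2.1}$$

Indeed, the covariance of a local function has compact support by (H1), and local functions are dense. For $k'\in T_x\Gamma$ set

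$$\alpha(k')=(1-|k'|^2/\tau^2)^{1/2}\in\mathbb R_+\cup i\mathbb R_+,\quad \xi^\pm=k'\pm\tau\alpha(k')\nu,\quad E^\pm(s,k')=e^{\pm i\tau\alpha(k')s}(1,\xi^\pm/\tau).\tag{2.2}$$

The letter $\alpha$ alone means $\alpha(k)$.

A *field* is a function $U=(p,V)$ on $\{(f,s):s>-f(0)\}$. It is differentiated through its realizations
$$y+s\nu\mapsto e^{ik\cdot y}U(f(\cdot+y),s),\qquad y\in T_x\Gamma,$$
so that $\nabla=iK+\nu\partial_s$. It is *admissible* if $U$ and $\mathcal AU$ are square integrable for bounded $s$, and if extending the constrained component by zero creates no singular term in $\mathcal AU$. We write $\|U\|$ for the $L^2$ norm on $\mathcal S=\{-f(0)<s<0\}$.

A *profile* is a function $B(f,s)$ with the following properties. It is compactly supported in $s$ and local in $f$, uniformly in $s$. The map $(y,s)\mapsto B(f(\cdot+y),s)$ is smooth on $\mathbb R^{n+1}$, with derivatives bounded uniformly in $f$. Its constrained component vanishes for $s<-f(0)+c$, for some $c>0$.

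**Lemma 2.1.** *An admissible field which vanishes for $s>s_0\ge0$ is a limit, in the graph norm of $\mathcal A$, of profiles which vanish for $s>s_0$.*

*Proof.* By a partition of unity, the field is supported either in $s>-3/4$ or in $s<-1/4$. In the first case, translate it downwards by a small $\delta$. In the second, translate the constrained component upwards and the other one downwards, and cut off the latter below $s=-f(0)$ with a Lipschitz function of $s+f(0)$. This gives a field on $X\times\mathbb R$, in the domain of $\mathcal A$, whose restriction is close to the given field.

Now mollify in $(y,s)$ at a scale much smaller than $\delta/L$. Mollification is bounded from $L^2$ to the graph norm. Before applying it we may therefore replace the field by an $L^2$-close local function with the same support conditions. ∎

For a profile, stationarity gives $\operatorname{Re}\int\mathbb E(\mathcal AB\cdot\bar B)\,ds=0$. Hence Green's formula holds for admissible fields, with no contribution from the rough boundary.

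For $0\le\gamma\le1$ let $\mathcal L_\gamma=\mathcal A-i\tau+\gamma1_{s<0}$. A *corrector* is an admissible field such that

$$\mathcal L_\gamma U=0,\qquad U=E^-(s,k)+E^+(s,K)g\ \text{ for }s>0,\qquad\langle K\rangle^{1/2}g\in\mathcal H.\tag{2.3}$$

Its reflection kernel is

$$R_\gamma(x,\tau,k;dk')=|\mathbb Eg|^2\delta_k(dk')+\frac{\alpha(k')}{\alpha(k)}\,\mathfrak s_g(k')\,1_{|k'|<\tau}\,dk'.\tag{2.4}$$

We put $R=R_0$ whenever a corrector with $\gamma=0$ exists. An admissible field equal to $E^+(s,K)g$ for $s>0$ is called *outgoing*. In the next lemma, $C$ depends only on an upper bound for $\tau$.

**Lemma 2.2.** *(i) For $\gamma>0$ there is a unique corrector $(U_\gamma,g_\gamma)$. For $\gamma\ge0$, every corrector satisfies*
$$\int R_\gamma(dk')=1-\gamma\|U\|^2/\alpha,\qquad\|\tilde g\|\le C\|U\|.\tag{2.5}$$

*(ii) If $U$ is outgoing and $\gamma>0$, then $\|U\|\le\gamma^{-1}\|\mathcal L_\gamma U\|$ and $\|g\|\le C\gamma^{-1}\|\mathcal L_\gamma U\|$.*

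*(iii) A corrector with $\gamma=0$ exists if and only if $\liminf_{\gamma\to0}\|U_\gamma\|<\infty$. In that case $\|U_\gamma\|$ is bounded and $R_\gamma\to R_0$ in total variation. Thus $R_0$ is a probability which does not depend on the choice of the corrector.*

*Proof.* Let $Q(g)=\langle\operatorname{Re}\alpha(K)g,g\rangle$. Green's formula gives $Q(g)+\gamma\|U\|^2=\alpha$ for a corrector, and

$$Q(g)+\gamma\|U\|^2=\operatorname{Re}\langle\mathcal L_\gamma U,U\rangle\tag{2.6}$$

for an outgoing field. The set $\mathcal S$ contains the flat strip $-1<s<0$, so
$$\|\langle K\rangle^{1/2}p(0)\|\le C\|p\|_{H^1(\mathcal S)}\le C(\|U\|+\|\mathcal L_\gamma U\|).$$
These relations give (2.5), (ii) and uniqueness.

Eliminating $V$, the corrector problem becomes

$$\frac{i}{\tau+i\gamma}\langle\nabla p,\nabla q\rangle-i(\tau+i\gamma)\langle p,q\rangle+\langle\alpha(K)p(0),q(0)\rangle=2\alpha\,\mathbb E\,\overline{q(0)}.\tag{2.7}$$

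Here $p,q\in H^1(\mathcal S)$, with zero trace on the rough boundary in the Dirichlet case, and $g=p(0)-1$. For $\gamma>0$ the real part of this form is coercive, which gives existence.

If $\|U_\gamma\|$ is bounded along a sequence $\gamma\to0$, a weak limit solves (2.7) with $\gamma=0$. Conversely, given $U_0$, apply (2.6) to $U_\gamma-U_0$, whose residual is $-\gamma U_0$. This yields $\|U_\gamma-U_0\|\le\|U_0\|$ and $Q(g_\gamma-g_0)\le\gamma\|U_0\|^2$. Finally, Cauchy–Schwarz gives $\|R_\gamma-R_0\|_{TV}\le2\,(Q(g_\gamma-g_0)/\alpha)^{1/2}$. ∎

Fix a smooth function $\theta(s)$, equal to 0 for $s\le-1/2$ and to 1 for $s\ge-1/4$.

**Lemma 2.3.** *Let $\gamma,\delta>0$ and let $\mathcal K$ be a compact set of incidences. There is a family of fields*
$$U'=\theta\,[E^-(s,k)+E^+(s,K)g']+B',\qquad g'=\sum_ja_j\big(r_j+\chi_j(K/\tau)m_j\big),\qquad B'=\sum_ja_jB_j,\tag{2.8}$$
*such that $\|\mathcal L_\gamma U'\|+\|g'-g_\gamma\|\le\delta$ on $\mathcal K$. The sums are finite and the $a_j(x,\tau,k)$ form a smooth partition of unity near $\mathcal K$. The $r_j$ are constants, the $\chi_j\in C_c^\infty(\mathbb R^n)$ vanish near the unit sphere, the $m_j$ are local and centred, and the $B_j$ are profiles vanishing for $s>0$.*

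*Proof.* Fix an incidence and let $g_1=\mathbb Eg_\gamma+\chi(K/\tau)\tilde g_\gamma$. By (2.1), $\langle K\rangle^{1/2}(g_\gamma-g_1)\to0$ as $\chi$ increases to 1 off the unit sphere.

Extend $E^+(s,K)(g_\gamma-g_1)$ from $s>0$ to $s<0$, with $V\cdot\nu$ odd and the other components even, and multiply by $\theta$. The resulting field $U_1$ is admissible, and its graph norm on $\mathcal S$ tends to zero. The field $U_\gamma-U_1-\theta[E^-+E^+g_1]$ vanishes for $s>0$, so Lemma 2.1 approximates it by a profile. With $\chi$ fixed, we may also replace $\tilde g_\gamma$ by a centred local function.

We obtain a field of the form (2.8), with a single term, whose residual at the chosen incidence is as small as we wish. For fixed $(r,\chi,m,B)$ the residual is continuous in the incidence, so it remains small nearby. A partition of unity and Lemma 2.2(ii) finish the proof. ∎

In particular $U_\gamma$ and $g_\gamma$ are continuous in the incidence. By Lemma 2.2(iii), $R$ is a Borel kernel on a Borel set.

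### 2.2 Traces of free waves and random symbols

Let $Y=\mathbb R_t\times\Gamma$. Points of $T^*Y$ are written $q=(t,x,\tau,k)$, the symbol of $\varepsilon\partial_t$ being $-i\tau$. On $\Sigma=\{|k|<\tau\}$ define
$$\ell^\pm(q)=(x-t\xi^\pm/\tau,\ \xi^\pm).$$
This is the state at time 0 of the free ray which enters ($+$) or leaves ($-$) the domain at $q$. By convexity, the maps $\ell^\pm$ are symplectomorphisms onto open sets. The billiard map is $\kappa=(\ell^-)^{-1}\ell^+$.

For $a\in C_c^\infty(\Sigma)$ put
$$J^\pm[a]v(t,x)=(2\pi\varepsilon)^{-n}\int_{\pm\xi\cdot\nu(x)>0}e^{i(x\cdot\xi-t|\xi|)/\varepsilon}\,a(t,x,|\xi|,\Pi_x\xi)\,\hat v(\xi/\varepsilon)\,d\xi .$$
The mixed Hessian of the phase has determinant of modulus $\alpha\neq0$. So $J^\pm[a]:L^2(\mathbb R^n)\to L^2(Y)$ is a semiclassical Fourier integral operator of order zero associated with $(\ell^\pm)^{-1}$. By the standard calculus [GuS, Zw], it is uniformly bounded and moves microsupports by this map. Modulo $O(\varepsilon)$ in norm,

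$$\begin{gathered}\operatorname{Op}(b)J^\pm[a]=J^\pm[ab]=J^\pm[a]\operatorname{Op}(b\circ(\ell^\pm)^{-1}),\\ J^\pm[a]J^\pm[b]^*=\operatorname{Op}(a\bar b/\alpha),\qquad J^\pm[b]^*J^\pm[a]=\operatorname{Op}\big((a\bar b/\alpha)\circ(\ell^\pm)^{-1}\big).\end{gathered}\tag{2.9}$$

For functions on $Y$ we define $w_\varepsilon[\cdot]$ by a positive quantization, so that it is a positive measure.

A *random symbol* is a finite sum of $\mathcal H$-valued terms $a(q)\,c(t,x,\tau,K)\,m$. Here $a\in C_c^\infty(\Sigma)$, $m$ is local, and either $c\in C_c^\infty(T^*Y)$ or $c=1$. Such a term is quantized as
$$\operatorname{Op}(c)\,m_\varepsilon\operatorname{Op}(a),\qquad m_\varepsilon(x)=m(f(\cdot+x/\varepsilon)).$$
When necessary, $c$ is tacitly multiplied by a cutoff in $(t,x,\tau)$ equal to 1 near the support of $a$. We abbreviate $c(t,x,\tau,K)$ to $c(K)$.

### 2.3 The asymptotic solution

Fix $T>0$ and $0<\gamma\le1$. We approximate the solution of

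$$\partial_tW^\gamma+\mathcal AW^\gamma+\gamma\varepsilon^{-1}1_{S_\varepsilon}W^\gamma=0.\tag{2.10}$$

Let $\mathcal O$ be the open set of $q\in\Sigma\cap\{t>0\}$ such that, for some $j\ge1$, $\kappa^jq$ is defined and has time greater than $T$. The data are *prepared* if $W^\gamma(0)=\mathbf e(D)v_0+o(1)$ in $L^2$, where $v_0$ is deterministic and bounded, has a Wigner measure $\mu$, and is microlocalized in a compact set $\mathcal C_0\subset\mathring T^*\Omega\cap\ell^-(\mathcal O)$. The distribution of the first impact is $\lambda_0=((\ell^-)^{-1})_*\mu$.

We make the following choices, in this order.

1. Take $\psi\in C_c^\infty(\mathcal O,[0,1])$. Let $\mathcal C_1$ be the set of iterates $\kappa^jq$, $j\ge0$, with time at most $T$, where $q\in\operatorname{supp}\psi\cup(\ell^-)^{-1}\mathcal C_0$. It is a compact subset of $\mathcal O$.
2. Take $\phi\in C_c^\infty(\mathcal O,[0,1])$ equal to 1 on $\mathcal C_1$, and a real $\phi_+\in C_c^\infty(\mathcal O)$ equal to 1 near $\operatorname{supp}\phi\cup\operatorname{supp}\psi$.
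3. Take a real $\phi_-\in C_c^\infty(\Sigma\cap\{t>0\})$ equal to 1 near $\kappa(\operatorname{supp}\phi_+)\cup(\ell^-)^{-1}\mathcal C_0$.
4. Given $\delta>0$, apply Lemma 2.3 to the incidences of $\operatorname{supp}\phi_-$. All symbols in $q$ are then cut off outside a neighbourhood of $\operatorname{supp}\phi_-$ contained in $\{t>0\}$.

The radiated amplitude and the near field are the random symbols
$$F=\phi\,\mathbb Eg'+\psi(K)\tilde g',\qquad \mathcal N(s)=\theta(s)E^+(s,K)1_{|K|>\tau}\,g'+B'(s).$$
Put $U''=\theta[E^-(s,k)+E^+(s,K)F]+\mathcal N$ and $r''=\mathcal L_\gamma U''$, both extended by zero below $s=-f(0)$. On $\mathcal C_1$ the fields $U''$ and $U'$ differ only by propagating waves, whose modulus is constant in $s$. Therefore

$$\|r''\|\le\delta+C\,\|(1-\psi(K))1_{|K|<\tau}\,\tilde g'\|\quad\text{on }\mathcal C_1,\tag{2.11}$$

where $C$ depends only on $\theta$.

One reflection is described by $\mathcal T=J^+[\alpha\phi_+]^*\operatorname{Op}(F)J^-[\phi_-]$. The operator $\operatorname{Op}(F)$ is pseudolocal in $t$, and on $\operatorname{supp}\phi_+$ the map $\kappa$ increases $t$ by at least a positive constant. Hence $\mathcal T^N=O(\varepsilon^\infty)$ for some $N$ independent of $\delta$. Set $v=\sum_{j<N}\mathcal T^jv_0$ and $h=J^-[\phi_-]v$. Then

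$$v=v_0+J^+[\alpha\phi_+]^*\operatorname{Op}(F)h+O(\varepsilon^\infty).\tag{2.12}$$

The asymptotic solution is
$$W^{\rm app}=\theta(\rho/\varepsilon)\,\mathbf e(D)e^{-it|D|}v+\chi(\rho)\operatorname{Op}(\mathcal N(\rho/\varepsilon))h .$$
The last term is written in the normal coordinates $x+\rho\nu(x)$, and $\chi$ is a cutoff equal to 1 near 0.

**Lemma 2.4.** *With an absolute constant $C$, and $o(1)$ uniform in $f$,*
$$\sup_{t\le T}\|W^\gamma-W^{\rm app}\|^2_{L^2(\Omega_\varepsilon)}+\frac\gamma\varepsilon\|W^\gamma-W^{\rm app}\|^2_{L^2([0,T]\times S_\varepsilon)}\le\frac C\gamma\int_{-L}^0\|\operatorname{Op}(r''(s))h\|^2_{L^2([0,T]\times\Gamma)}\,ds+o(1).$$
*In $S_\varepsilon$ we have $W^{\rm app}(t,x+\varepsilon s\nu)=\operatorname{Op}(U''(s))h+O(\varepsilon)$ in $L^2([0,T]\times\Gamma)$, uniformly in $s$.*

*Proof.* For $0\le t\le T$, the rays carrying $v$ enter $\Omega$ only in $\operatorname{supp}\phi_+$ and leave it only where $\phi_-=1$. So the free wave is negligible near $\partial\Omega\setminus\Gamma$. At $x+\varepsilon s\nu$ it equals $J^-[E^-(s)]v+J^+[E^+(s)]v+O(\varepsilon^\infty)$, with the symbols cut off near these exits and entries. By (2.9) and (2.12), this is
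$$\operatorname{Op}\big(E^-(s,k)+E^+(s,K)F\big)h+O(\varepsilon).$$
The second assertion follows.

The constrained component of $W^{\rm app}$ vanishes near $\partial\Omega_\varepsilon$. Also $W^{\rm app}(0)=W^\gamma(0)+o(1)$, because rays which enter at positive times are outside $\overline\Omega$ at time 0.

Let $\mathsf r=(\varepsilon\partial_t+\varepsilon\mathcal A+\gamma1_{S_\varepsilon})W^{\rm app}$. The free wave contributes only through $\theta'$ and $\gamma\theta$. For the near field, use
$$\varepsilon\nabla=\nu\partial_s+(I+O(\varepsilon s))\,\varepsilon\nabla_\Gamma,\qquad\varepsilon\nabla_\Gamma m_\varepsilon=(i\Pi_x\mathsf Dm)_\varepsilon ,$$
the second formula being applied to profiles. To leading order, $\varepsilon\nabla_\Gamma$ and $\varepsilon\partial_t$ thus act on the symbols as $iK$ and $-i\tau$. Consequently, in $L^2([0,T]\times\Gamma)$, we have $\mathsf r=\operatorname{Op}(r''(s))h+O(\varepsilon)$ for $s<0$ and $\mathsf r=O(\varepsilon e^{-cs})$ for $s>0$.

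The difference $w=W^{\rm app}-W^\gamma$ satisfies
$$\tfrac12\tfrac d{dt}\|w\|^2+\gamma\varepsilon^{-1}\|w\|^2_{L^2(S_\varepsilon)}=\varepsilon^{-1}\operatorname{Re}\langle\mathsf r,w\rangle .$$
In $\Omega$ the source $\varepsilon^{-1}\mathsf r$ is $O(\sqrt\varepsilon)$ in $L^1_tL^2_x$. In $S_\varepsilon$ we absorb $w$ into the damping term by Young's inequality. ∎

## 3. Wigner measures of the scattered field

### 3.1 Decoupling of the incident wave from the wall

For $z\in\mathbb Z^n$, let $1_z$ be the indicator of the cell $\Gamma\cap\varepsilon(z+[0,1)^n)$, acting on $L^2(Y)$. A *propagator of order $j$* is a product of $j$ factors $J^-[\phi_-]J^+[\alpha\phi_+]^*$ and of pseudodifferential operators with compactly supported symbols. It is deterministic, and is associated with $\kappa^j$ on a compact set.

**Lemma 3.1.** *Let $\mathcal U$ be a propagator of order $j$. If $j\ge1$, then $\sup_{z,z'}\|1_{z'}\mathcal U1_z\|\to0$. If $j\ge0$ and $\mu$ satisfies (H5), then $\sup_z\|1_z\,\mathcal UJ^-[\phi_-]v_0\|\to0$.*

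*Proof.* After extraction, the cells converge to points $x,x'$. We may assume these are in $\Gamma$, since $\mathcal U$ is negligible near $\partial\Omega\setminus\Gamma$. In a chart at $x$, consider a Fourier multiplier $b=b_1(\tau)b_0(k/\tau)$, where $b_1$ is a fixed cutoff equal to 1 on the frequencies involved. Cells have area $O(\varepsilon^{n-1})$. Computing a Hilbert–Schmidt norm for each $\tau$ therefore gives
$$\|b(\varepsilon D)1_z\|\le C\|b_0\|_{L^2}.$$
The values of $k/\tau$ at $x$ which $\mathcal U$ connects to $x'$ form a compact set, which is null by (H2). Take $b_0=1$ near this set, with arbitrarily small $L^2$ norm. Then $1_{z'}\mathcal U(1-b(\varepsilon D))1_z=O(\varepsilon^\infty)$, which proves the first assertion.

For the second, let $h_0=\mathcal UJ^-[\phi_-]v_0$. Its Wigner measure is at most $C\kappa^j_*\lambda_0$. Hence $\limsup\|1_z(1-b(\varepsilon D))h_0\|^2$ is bounded by $C\int|1-b|^2\,d\kappa^j_*\lambda_0$, the integral being restricted to the points over $x$. By (H5), this integral and $\|b_0\|_{L^2}$ can be made small simultaneously. ∎

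**Proposition 3.2.** *Let $G$ be a random symbol, and let $b\in C_c^\infty(T^*Y)$ or $b\in C_c^\infty(\mathbb R_t)$. The expectation of*
$$\langle\operatorname{Op}(b)\operatorname{Op}(G)h,\operatorname{Op}(G)h\rangle-\int\langle b(K)G(q),G(q)\rangle_{\mathcal H}\,dw_\varepsilon[h](q)$$
*tends to zero. If $\mu$ satisfies (H5), this difference tends to zero in $L^2(\mathbb P)$.*

*Proof.* **Step 1. Reduction.** Expanding $G$ leads to operators $\bar m_\varepsilon\operatorname{Op}(c)m'_\varepsilon$, where $c$ is compactly supported or is a function of $t$. Taking the expectation multiplies the kernel of $\operatorname{Op}(c)$ by $\langle e^{i(x'-x)\cdot\mathsf D/\varepsilon}m',m\rangle$. This factor is bounded and uniformly continuous in $(x'-x)/\varepsilon$, and $x'-x=\Pi_x(x'-x)+O(|x'-x|^2)$. Mollify it and apply Schur's test. Up to an arbitrarily small error in norm, the expectation is then a pseudodifferential operator whose symbol is arbitrarily close to $\langle c(K)m',m\rangle$. These expectations produce the integral in the statement.

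It remains to treat the centred part $\mathcal Y$. At the cost of a uniformly small error in norm, we truncate its kernel to $|x-x'|\le C\varepsilon$. Then $\mathcal Y=\sum_y\mathcal Y_y$, where $\mathcal Y_y=1_y\mathcal Y$ is centred and depends on $f$ only within a bounded distance of $y$.

By construction, $\operatorname{Op}(a)h$ is a finite sum of words
$$H=\mathcal U_Jm^J_\varepsilon\cdots\mathcal U_1m^1_\varepsilon h_0 .$$
The $m^i$ are local and centred, the $\mathcal U_i$ are propagators of order at least 1, and $h_0$ is as in Lemma 3.1. We must estimate $\langle\mathcal YH,H'\rangle$ for two such words. Let $d_\varepsilon\to0$ bound all the norms $\|1_{z'}\mathcal U_i1_z\|$.

Write $z\sim z'$ if $|z-z'|\le r$, and put $\hat1_y=\sum_{z\sim y}1_z$. Choose $r$ so large that $\mathcal Y_y=\hat1_y\mathcal Y_y\hat1_y$, and that the random factors attached to two sets of cells are independent when no cell of one is a neighbour of a cell of the other.

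**Step 2. Recollisions.** For $\mathbf z=(z_1,\dots,z_j)$ let
$$X_{\mathbf z}=\mathcal U_jm^j_\varepsilon1_{z_j}\cdots\mathcal U_1m^1_\varepsilon1_{z_1}h_0 .$$
The cells are disjoint. Summing first over $z_j$, then over $z_{j-1}$, and so on, we find for every $f$

$$\sum_{\mathbf z}\|X_{\mathbf z}\|^2\le C,\qquad\sum_{\mathbf z}\sup_y\|\hat1_yX_{\mathbf z}\|^2\le Cd_\varepsilon^2\quad(j\ge1).\tag{3.1}$$

Call $\mathbf z$ *separated* if no two of its entries are neighbours. Let $A$ be deterministic and let $\mathbf z,\mathbf z'$ be separated. Then $\mathbb E\langle AX_{\mathbf z},AX_{\mathbf z'}\rangle=0$ unless every entry of each tuple has a neighbour in the other, since an isolated factor is centred and independent of the rest. Each $\mathbf z$ has boundedly many such partners. So for any deterministic set $\mathcal Z$ of separated $j$-tuples,

$$\mathbb E\Big\|A\sum_{\mathbf z\in\mathcal Z}X_{\mathbf z}\Big\|^2\le C\sum_{\mathbf z\in\mathcal Z}\mathbb E\|AX_{\mathbf z}\|^2.\tag{3.2}$$

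Let $H_j$ be the sum of $X_{\mathbf z}$ over separated $j$-tuples, and let $H_j^y$ be the part of this sum in which some entry is a neighbour of $y$. A given tuple occurs for boundedly many $y$. Thus (3.1) and (3.2) give

$$\sum_y\mathbb E\|\hat1_yH^y_j\|^2\le Cd_\varepsilon^2.\tag{3.3}$$

Moreover
$$\mathcal U_{j+1}m^{j+1}_\varepsilon H_j-H_{j+1}=\mathcal U_{j+1}m_\varepsilon^{j+1}\sum_y1_yH_j^y .$$
All operators are bounded uniformly in $f$, so induction gives $\mathbb E\|H-H_J\|^2\le Cd_\varepsilon^2$.

The pair $(H_J-H_J^y,\ H'_{J'}-H'^{\,y}_{J'})$ is independent of $\mathcal Y_y$, so the corresponding matrix element of $\mathcal Y_y$ has mean zero. Summing over $y$ and using (3.3) with Cauchy–Schwarz, we get $|\mathbb E\langle\mathcal YH,H'\rangle|\le Cd_\varepsilon$.

**Step 3. Second moment.** Under (H5), Lemma 3.1 extends the second bound of (3.1) to $j=0$, after enlarging $d_\varepsilon$. Write
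$$|\langle\mathcal YH,H'\rangle|^2=\sum_{y,y'}\big\langle(\mathcal Y_y\otimes\mathcal Y_{y'}^*)\,H\otimes H',\ H'\otimes H\big\rangle .$$
Repeat Step 2 for $X_{\mathbf z}\otimes X'_{\mathbf z'}$, inserting the factors of the first word and then those of the second. The bounds (3.1) hold with $\hat1_y$ acting on either factor, and (3.2) holds for jointly separated tuples. So $H\otimes H'$ may be replaced, with mean square error $O(d_\varepsilon^2)$, by the sum $\mathbf H$ over jointly separated tuples.

Let $\mathbf H^{y,y'}$ be the part of $\mathbf H$ containing a neighbour of $y$ or of $y'$. The same two bounds give
$$\sum_{y,y'}\mathbb E\|(\hat1_y\otimes\hat1_{y'})\mathbf H^{y,y'}\|^2+\sum_{y\sim y'}\mathbb E\|(\hat1_y\otimes\hat1_{y'})\mathbf H\|^2\le Cd_\varepsilon^2 .$$
The same applies to $H'\otimes H$. For $y\not\sim y'$, the operator $\mathcal Y_y\otimes\mathcal Y^*_{y'}$ is centred and independent of the remaining parts of both sums. Hence $\mathbb E|\langle\mathcal YH,H'\rangle|^2\le Cd_\varepsilon$. ∎

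### 3.2 The Wigner measure for an absorbing wall

Let $P_t^\gamma$ denote the random billiard with kernel $R_\gamma$, the particle being killed with the complementary probability. Kernels act on measures from the right. The total distribution of impacts is $\lambda^\gamma=\sum_{j\ge0}\lambda_0(R_\gamma\kappa)^j$. Each flight is labelled by the impact which ends it. Thus, over $\Omega$, the measure $\mu P^\gamma_t$ is the image of $\ell^-_*\lambda^\gamma$ by the free flow at time $t$.

**Theorem 3.3.** *Assume (H1) and (H2), and take either boundary condition. For prepared data and $t\le T$,*
$$\mathbb E\,w_\varepsilon[W^\gamma(t)]\longrightarrow\mathbf e\,\mathbf e^T\,\mu P^\gamma_t\quad\text{in }\mathcal D'(\mathring T^*\Omega).$$
*Under (H5), the convergence holds in probability without the expectation. Moreover*
$$\int_{t<T}\|U_\gamma\|^2\,\frac{d\lambda^\gamma}\alpha\le\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\,\mathbb E\|W^\gamma\|^2_{L^2([0,T]\times S_\varepsilon)}.\tag{3.4}$$

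*Proof.* **Step 1. The asymptotic solution.** Let $\lambda_\varepsilon=\alpha\,w_\varepsilon[h]$. By (2.9), $w_\varepsilon[v]-\ell^-_*\lambda_\varepsilon\to0$. The two terms on the right of (2.12) have disjoint microsupports. So (2.9) and Proposition 3.2 give
$$\lambda_\varepsilon=\lambda_0+\lambda_\varepsilon R'\kappa+o(1),$$
where $R'$ is (2.4) with $F$ in place of $g$. The error tends weakly to zero in expectation, and in probability under (H5).

The kernel $R'\kappa$ preserves continuous compactly supported test functions, and $(R'\kappa)^N=0$. By iteration,
$$\lambda_\varepsilon\longrightarrow\lambda'=\sum_{j<N}\lambda_0(R'\kappa)^j$$
in the same sense. On $\{t\le T\}$ this measure is carried by $\mathcal C_1$, where $\phi=1$.

As $\delta\to0$, Lemma 2.3 shows that $\lambda'$ converges in total variation to a measure $\lambda^\psi\le\lambda^\gamma$. It is the impact measure obtained from $R_\gamma$ by multiplying the specular part by $\phi^2$ and the diffuse part by $\psi^2$.

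**Step 2. The error.** Apply Proposition 3.2 to $r''(s)$ and integrate in $s$. The expectation of the left side of Lemma 2.4 has upper limit at most $C\gamma^{-1}\int_{t\le T}\|r''\|^2\alpha^{-1}d\lambda'$. By (2.11), the upper limit of this quantity as $\delta\to0$ is at most

$$\frac C\gamma\int_{t\le T}\big\|(1-\psi(K))1_{|K|<\tau}\,\tilde g_\gamma\big\|^2\,\frac{d\lambda^\gamma}\alpha .\tag{3.5}$$

The total killed mass cannot exceed the mass $|\mu|$. Hence, by (2.5),
$$\int\|\tilde g_\gamma\|^2\,\frac{d\lambda^\gamma}\alpha\le C\int\|U_\gamma\|^2\,\frac{d\lambda^\gamma}\alpha\le\frac{C|\mu|}\gamma .$$
By (H2), for every $(t,x,\tau)$ with $t>0$, almost every $k'$ gives a point of $\mathcal O$. The spectral measure of $\tilde g_\gamma$ is absolutely continuous. So (3.5) tends to zero, by dominated convergence, as $\psi$ increases to $1_{\mathcal O}$.

**Step 3. Conclusion.** On compact subsets of $\Omega$ we have $W^{\rm app}(t)=\mathbf e(D)e^{-it|D|}v+O(\varepsilon^\infty)$. As $\psi$ increases, the part of $\lambda^\psi$ corresponding to flights begun by time $T$ increases to that of $\lambda^\gamma$. Letting $\varepsilon\to0$, then $\delta\to0$, then $\psi\uparrow1_{\mathcal O}$ proves the convergence.

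By Lemma 2.4 and Proposition 3.2,
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\mathbb E\|W^{\rm app}\|^2_{L^2([0,T]\times S_\varepsilon)}\ge\int_{t<T}\|U''\|^2\,\frac{d\lambda'}\alpha .$$
Lemma 2.2(ii) gives $\|U''-U_\gamma\|\le\gamma^{-1}\|r''\|$. The same three limits now yield (3.4). ∎

### 3.3 Proof of Theorem 1.1

Let $W$ be the lossless solution with the same initial value as $W^\gamma$, and put
$$\Lambda_\varepsilon=\varepsilon^{-1}\|W\|^2_{L^2([0,T]\times S_\varepsilon)}.$$
The difference $W^\gamma-W$ solves (2.10) with source $-\gamma\varepsilon^{-1}1_{S_\varepsilon}W$. The energy identity gives

$$\sup_{t\le T}\|W^\gamma-W\|^2\le\gamma\Lambda_\varepsilon,\qquad\varepsilon^{-1}\|W^\gamma\|^2_{L^2([0,T]\times S_\varepsilon)}\le4\Lambda_\varepsilon .\tag{3.6}$$

**Lemma 3.4.** *Suppose the data are prepared and $\liminf_\varepsilon\mathbb E\Lambda_\varepsilon<\infty$. Then the random billiard issued from $\mu$ is well defined on $[0,T)$. For $t<T$, $\mu P_t^\gamma\to\mu P_t$ in total variation as $\gamma\to0$.*

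*Proof.* All impact measures are restricted to $t<T$. By (3.4) and (3.6), $\int\|U_\gamma\|^2\alpha^{-1}d\lambda^\gamma\le C$ uniformly in $\gamma$.

Suppose that $\lambda_j^\gamma=\lambda_0(R_\gamma\kappa)^j$ converges in total variation to a measure $\lambda_j$, as it does for $j=0$. Apply Fatou's lemma to $\min(M,\|U_\gamma\|^2)$ and let $M\to\infty$. This gives $\int\liminf\|U_\gamma\|^2d\lambda_j\le C$. By Lemma 2.2(iii), $R$ exists and $R_\gamma\to R$ at $\lambda_j$-almost every point. Hence $\lambda^\gamma_{j+1}\to\lambda_jR\kappa$, and the induction continues.

By (2.5), the diffuse part of $R_\gamma$ has mass at most $C\|U_\gamma\|^2/\alpha$. Passing to the limit, the expected number of diffuse reflections before $T$ is finite. After the last one, the trajectory is almost surely regular by (H2). If there is none, it is regular up to time $T$ by the definition of $\mathcal O$. So the process is well defined.

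For each $j$, the part of $\mu P_t^\gamma$ with exactly $j$ reflections converges. The masses of the limits add up to $|\mu|$, which is at least $|\mu P^\gamma_t|$. This implies convergence in total variation. ∎

*Proof of (a).* Fix $T>t$. We have $W(0)=\mathbf e(D)v^++\mathbf e(-D)v^-$, and complex conjugation turns the second term into $\mathbf e(D)\overline{v^-}$.

Let $0\le b\le1$ be a cutoff supported in $\mathring T^*\Omega\cap\ell^-(\mathcal O)$. By (H4), this open set has full $\mu^\pm$-measure. The data
$$\big(i\varepsilon\operatorname{Op}(b/|\xi|)v^+,\ \operatorname{Op}(b)v^+\big)$$
are prepared, with measure $b^2\mu^+$. By (H3), their distance to $\mathbf e(D)v^+$ in energy has an upper limit in $\varepsilon$ which tends to zero as $b\uparrow1$. Energy is conserved, so it suffices to treat these data.

For them, $\Lambda_\varepsilon$ is bounded uniformly in $\varepsilon$ and $f$ by Lemma 4.1(i). Combine (3.6), Theorem 3.3 and Lemma 3.4, letting $\varepsilon\to0$ and then $\gamma\to0$. This shows that the convergence statements of Theorem 3.3 hold with $\gamma=0$.

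The same applies to $\overline{v^-}$. The two parts of the solution are polarized along the orthogonal vectors $\mathbf e(\xi)$ and $\mathbf e(-\xi)$. By Cauchy–Schwarz, the trace of their cross Wigner transform tends to zero in $L^1(\mathbb P)$. ∎

*Proof of (b).* By (H2), almost every $Z$ has a regular trajectory. The data (1.3) are then prepared, with $\mu=\delta_Z$, and (H5) holds. Lemma 4.1(ii) gives $\int_{\mathcal C}\Lambda_\varepsilon\,dZ\le C$. By Fatou's lemma, Lemma 3.4 applies to almost every $Z$. Now
$$\mathbb E\big|\langle\mathcal E^Z_\varepsilon(t),a\rangle-P_ta\big|\le C(\gamma\,\mathbb E\Lambda_\varepsilon)^{1/2}+\mathbb E\big|\tfrac12\langle\operatorname{Tr}w_\varepsilon[W^\gamma(t)],a\rangle-P^\gamma_ta\big|+|P^\gamma_ta-P_ta| .$$
Integrate over $\mathcal C$, and let $\varepsilon\to0$ and then $\gamma\to0$, using dominated convergence. The same proof applies to the matrix $w_\varepsilon[W(t)]$. ∎

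Looking at the first impact, we see in particular that $R$ exists for almost every incidence.

**Remark 3.5.** The reduction to prepared data also applies to (2.10). For every fixed $0<\gamma\le1$, the convergence statements of Theorem 1.1(a), with $P^\gamma_t$ in place of $P_t$, therefore hold for both boundary conditions and every domain satisfying (H2).

### 3.4 Proof of Theorem 1.2

Part (a) is proved in Section 4.2. We may take $a$ real.

**Step 1. Reciprocity.** Let $\mathcal V(t)=e^{-t\mathcal A}$ and
$$\Psi_Z=2^{-1/2}\,\mathbf e(\eta)\chi\varphi_Z,\qquad A_a=(2\pi\varepsilon)^{-n}\int a(Z)\,\langle\cdot,\Psi_Z\rangle\Psi_Z\,dZ .$$
The matrix form of Theorem 1.1(b) gives, for $t\ge0$ and test functions $a,b$,

$$(2\pi\varepsilon)^n\,\mathbb E\operatorname{Tr}\big(\mathcal V(t)^*A_a\mathcal V(t)A_b\big)=(2\pi\varepsilon)^{-n}\,\mathbb E\iint a(Z')b(Z)\,|\langle\mathcal V(t)\Psi_Z,\Psi_{Z'}\rangle|^2\,dZ\,dZ'\longrightarrow\int b\,P_ta\,dZ .\tag{3.7}$$

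The map $(p,V)\mapsto(\bar p,-\bar V)$ reverses time and sends $\Psi_Z$ to $\Psi_{\iota Z}$. Hence

$$\int b\,P_ta\,dZ=\int(a\circ\iota)\,P_t(b\circ\iota)\,dZ .\tag{3.8}$$

For an absolutely continuous initial law, the impact times have densities. The particle is then almost surely in $\Omega$ at any given time. Letting $b\uparrow1$ in (3.8) shows that Lebesgue measure is invariant. Since $|\xi|$ is conserved, for almost every $\tau$ the process defines a Markov semigroup $\mathcal P_t$ on $L^1(\Omega\times\{|\xi|=\tau\})$ which preserves the constants. It is strongly continuous, because paths are continuous at $t=0$. We fix such a $\tau$ for which (a) also holds.

**Step 2. Convergence to equilibrium.** We use a theorem of Pichór and Rudnicki [PR]. Suppose that a strongly continuous Markov semigroup on $L^1$ has exactly one invariant density, that this density is positive almost everywhere, and that some $\mathcal P_t$ dominates a nonzero positive integral operator. Then every density converges in $L^1$ to the invariant one.

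Start from any density. By convexity, two points of $\Gamma$ are joined by a chord through $\Omega$ unless they have the same tangent hyperplane. By (a), the second impact point therefore has a positive density on $\Gamma$ outside at most one hyperplane. The third has a positive density almost everywhere on $\Gamma$, and so has the direction emitted there. Thus $\int_0^\infty\mathcal P_t\varrho\,dt>0$ almost everywhere for every density $\varrho$. If there were two invariant densities, the positive and negative parts of their difference would be invariant with disjoint supports. So the invariant density is unique.

Next consider the histories whose first three reflections, at $x_1,x_2,x_3$, are diffuse. The starting point determines $x_1$. The triple formed by $x_2$, $x_3$ and the last direction has a density. The function $|x_1-x_2|+|x_2-x_3|$ has a nonzero gradient in $x_2\in\Gamma$ unless the reflection at $x_2$ is specular, which is a null event here. Hence the time, position and direction of the third emission have a joint density. So does the state at time $t$, on the event that $t$ lies between the third and fourth impacts. This event has positive probability for some $t$, which provides the integral operator.

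Integration in $\tau$ gives the first assertion of (b). By (3.8), it follows that $P_ta\to\bar a$ in $L^1$. Together with Theorem 1.1(b), this gives the second assertion.

**Step 3. Eigenmodes.** We use the classical variance argument of quantum ergodicity, as in [GL, ZZ]. For $s>0$, the function $(4\pi s\varepsilon^2)^{n/2}e^{s\varepsilon^2\Delta}(x,x)$ is bounded by (4.2). By finite speed of propagation, it tends to 1 locally uniformly in $\Omega$. Convergence of the Laplace transforms yields, uniformly in $f$ and for continuous compactly supported $G$,

$$(2\pi\varepsilon)^n\sum_jG(\varepsilon\omega_j)\longrightarrow\int_{\Omega\times\mathbb R^n}G(|\xi|)\,dx\,d\xi .\tag{3.9}$$

The positive spectrum of $-i\mathcal A$ consists of the $\omega_j>0$, with orthonormal eigenvectors $W_j=2^{-1/2}(u_j,\nabla u_j/(i\omega_j))$. Extend $\bar a$ by zero to $\tau\le0$, and let
$$M_T=\frac1T\int_0^T\mathcal V(t)^*A_a\mathcal V(t)\,dt-\bar a(-i\varepsilon\mathcal A).$$
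Then $\sum_j|\langle A_aW_j,W_j\rangle-\bar a(\varepsilon\omega_j)|^2\le\|M_T\|_{HS}^2$. Since $(-i\varepsilon\mathcal A-|\eta|)\Psi_Z=O(\sqrt\varepsilon)$,
$$(2\pi\varepsilon)^n\operatorname{Tr}\big(A_a\,\bar a(-i\varepsilon\mathcal A)\big)\longrightarrow\int a\,\bar a\,dZ=\int\bar a^2\,dZ .$$
With (3.7) and (3.9), we obtain
$$(2\pi\varepsilon)^n\,\mathbb E\|M_T\|_{HS}^2\longrightarrow\frac1{T^2}\int_0^T\!\!\int_0^T\!\!\int a\,P_{|t-t'|}a\,dZ\,dt\,dt'-\int\bar a^2\,dZ .$$
By Step 2, the right side tends to zero as $T\to\infty$.

Finally, in $\Omega$ the function $u_j$ is microlocalized on $|\xi|=\varepsilon\omega_j$, where $W_j$ is polarized along $\mathbf e(\xi)$. So $\langle A_aW_j,W_j\rangle=\langle w_\varepsilon[u_j],a\rangle+o(1)$, uniformly for $\tau_1\le\varepsilon\omega_j\le\tau_2$. This proves (c). ∎

## 4. Appendix

### 4.1 The energy in the rough layer

**Lemma 4.1.** *The following bounds are uniform in $f$ and in small $\varepsilon$.*

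*(i) Take the Dirichlet condition and $\Gamma=\partial\Omega$. Suppose that the data are smooth and compactly supported in $\Omega$, and that $(\varepsilon\partial_t)^ju_\varepsilon$ has bounded energy for $j\le2$. Then $\Lambda_\varepsilon\le C$.*

*(ii) For either boundary condition and the data (1.3), $\int_{\mathcal C}\Lambda_\varepsilon\,dZ\le C$.*

*Proof.* Let $S'_\varepsilon=\Omega_\varepsilon\cap\{\rho<\varepsilon\}$, which has volume $O(\varepsilon)$. Caccioppoli's inequality for $\Delta u=\partial_t^2u$ gives

$$\Lambda_\varepsilon\le C\varepsilon^{-3}\sum_{j\le2}\int_0^T\!\!\int_{S'_\varepsilon}|(\varepsilon\partial_t)^ju|^2 .\tag{4.1}$$

(i) It suffices to bound $\varepsilon^{-3}\int_0^T\int_{S'_\varepsilon}u^2$ by the energy, for real $u$. We may replace $f(x/\varepsilon)$ on $\Gamma$ by smooth functions increasing to it. The Dirichlet Laplacians converge in the strong resolvent sense, and the constants below do not depend on the approximation.

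Let $\varrho=\rho+2L\varepsilon$ and $\mathcal X=(1-\varepsilon/\varrho)\chi(\rho)\nabla\rho$, where $\chi\ge0$ is a cutoff equal to 1 near 0. Multiply the equation by $\mathcal Mu=\mathcal X\cdot\nabla u+\frac12(\operatorname{div}\mathcal X)u$. With $\mathbf n$ the outer normal to $\Omega_\varepsilon$, we get
$$\int_0^T\!\!\int_{\Omega_\varepsilon}\Big(D\mathcal X(\nabla u,\nabla u)-\tfrac14(\Delta\operatorname{div}\mathcal X)u^2\Big)-\tfrac12\int_0^T\!\!\int_{\partial\Omega_\varepsilon}(\mathcal X\cdot\mathbf n)(\partial_{\mathbf n}u)^2=-\Big[\int_{\Omega_\varepsilon}\partial_tu\,\mathcal Mu\Big]_0^T .$$
The wall is a graph along the normals, so $\mathcal X\cdot\mathbf n\le0$. The first integrand is
$$\chi\,\varepsilon\big(\varrho^{-2}(\partial_\rho u)^2-\tfrac32\varrho^{-4}u^2\big)+O(|\nabla u|^2+\varrho^{-2}u^2).$$
On a normal segment starting at the wall, Hardy's inequalities read
$$\int\varrho^{-2}u^2\le4\int(\partial_\rho u)^2,\qquad\tfrac94\int\varrho^{-4}u^2\le\int\varrho^{-2}(\partial_\rho u)^2 .$$
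The first bounds by the energy the right side, the error terms, and the effect of the Jacobian $1+O(\varrho)$. Since $\frac94>\frac32$, the second then bounds $\varepsilon\iint\varrho^{-4}u^2$ by the energy. This proves (i), because $\varrho\le C\varepsilon$ on $S'_\varepsilon$.

(ii) The domains $\varepsilon^{-1}\Omega_\varepsilon$ satisfy a uniform cone condition. A point within $1/2$ of $\varepsilon^{-1}\Omega$ is the centre of a ball of radius $1/2$ in the domain. From any other point, move a distance $s\le1/2$ towards its projection. As $\pi$ is 1-Lipschitz, the ball of radius $s/(1+L)$ about the new point lies in the domain.

The Sobolev inequality is therefore uniform [AF, Chapter 4], and so is the $L^2\to L^\infty$ bound for the heat semigroup [Da, Section 2.4]. After scaling,

$$\|w\|_{L^\infty(\Omega_\varepsilon)}\le C\varepsilon^{-n/2}\|(1-\varepsilon^2\Delta)^nw\|_{L^2(\Omega_\varepsilon)}.\tag{4.2}$$

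Let $u^Z$ be the solution with data (1.3), and let $w=\int_{\mathcal C}c(Z)u^ZdZ$ with $\|c\|_{L^2}=1$. The map $c\mapsto\int c\,\varphi_Z\,dZ$ has norm at most $(2\pi\varepsilon)^{n/2}$. The data of $w$ are microlocalized in a compact subset of $\mathring T^*\Omega$, hence spectrally localized at frequencies of order $\varepsilon^{-1}$, modulo $O(\varepsilon^\infty)$. Therefore
$$\|(1-\varepsilon^2\Delta)^n(\varepsilon\partial_t)^jw(t)\|\le C\varepsilon^{1+n/2}\qquad(t\le T).$$
By (4.2) and duality in $c$, $\int_{\mathcal C}|(\varepsilon\partial_t)^ju^Z(t,x)|^2dZ\le C\varepsilon^2$ at every point. Insert this in (4.1). ∎

### 4.2 Positivity of the diffuse kernel

We prove Theorem 1.2(a). Fix $x$ and $k$. For $\zeta\in\mathbb C\setminus\mathbb R_+$, let $\beta_\zeta(k')=(\zeta-|k'|^2)^{1/2}$ with positive imaginary part. Let $p_\zeta$ solve, in the space used in (2.7),

$$\mathfrak a_\zeta(p,q):=\langle\nabla p,\nabla q\rangle-\zeta\langle p,q\rangle-i\langle\beta_\zeta(K)p(0),q(0)\rangle=\mathbb E\,\overline{q(0)}.\tag{4.3}$$

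It is the restriction to $\mathcal S$ of $(\mathsf H-\zeta)^{-1}\delta_{s=0}$, where $\mathsf H$ is the self-adjoint operator with form $\int\mathbb E|\nabla p|^2ds$ on $\{s>-f(0)\}$. So $p_\zeta$ exists and is holomorphic in $\zeta$. If a lossless corrector exists at $(x,\tau,k)$, its pressure divided by $-2i\tau\alpha$ solves (4.3) at $\zeta_0=\tau^2+i0$. We call this solution $p_{\zeta_0}$.

**Step 1. Boundary values.** Let $\zeta=\tau^2+i\delta$ and $w=p_\zeta-p_{\zeta_0}$. Then
$$\mathfrak a_\zeta(w,w)=i\delta\langle p_{\zeta_0},w\rangle+i\langle(\beta_\zeta-\beta_{\zeta_0})(K)p_{\zeta_0}(0),w(0)\rangle .$$
Both square roots lie in the closed first quadrant, so
$$|\beta_\zeta-\beta_{\zeta_0}|\le\delta/|\beta_\zeta|\le\min(\sqrt\delta,\,2\operatorname{Re}\beta_\zeta).$$
Taking imaginary parts and using Cauchy–Schwarz,
$$\delta\|w\|^2+\langle\operatorname{Re}\beta_\zeta(K)w(0),w(0)\rangle\le\delta\|p_{\zeta_0}\|^2+2\sqrt\delta\,\|p_{\zeta_0}(0)\|^2 .$$
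Fix $|k|<b<b'$ and put $G(\zeta)=1_{|K|<b}\,\widetilde{p_\zeta(0)}$. We have shown that $G(\tau^2+i\delta)\to G(\zeta_0)$ whenever $\tau>b'$ and a lossless corrector exists.

**Step 2. A Hardy space.** Taking $q=p_\zeta$ in (4.3) gives, for $\operatorname{Im}\zeta>0$,
$$\langle\operatorname{Re}\beta_\zeta(K)p_\zeta(0),p_\zeta(0)\rangle\le\operatorname{Im}\mathbb E\,p_\zeta(0).$$
On the quadrant $\{\operatorname{Re}\zeta>b'^2,\ \operatorname{Im}\zeta>0\}$, the function $\operatorname{Re}\beta_\zeta(k')$ is bounded below for $|k'|<b$. So $\|G\|^2$ has a harmonic majorant there. After a conformal map onto the disc, $G$ belongs to the Hilbert space valued Hardy class $H^2$.

By (2.1) and the spectral theorem, we may regard centred elements of $\mathcal H$ as functions in $L^2(dk';\ell^2)$, with $K$ acting as multiplication by $k'$. Fubini's theorem, applied to the Taylor coefficients, shows that $G(\cdot,k')\in H^2$ for almost every $k'$. A nonzero $H^2$ function has nonzero boundary values almost everywhere.

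Lossless correctors exist for almost every incidence, and $b,b'$ may be taken rational. In view of Step 1, it remains to exclude that $G(\cdot,k')$ vanishes identically for $k'$ in a set of positive measure.

**Step 3. Imaginary frequency.** Suppose that it does. By analytic continuation, the spectral density of $p_{-1}(0)$ vanishes on a set of positive measure.

The realization $u$ of $(\mathsf H+1)^{-1}\delta_{s=0}$ solves
$$(1-\Delta)u=e^{ik\cdot y}\delta_{s=0}\quad\text{in }\{s>-f(y)\},$$
with the boundary condition. This problem is coercive. Energy estimates with weights $e^{-c|y-y_0|}$, for small $c>0$, show that $u$ is uniformly locally bounded in $H^1$. Together with interior regularity, they also show that changing $f$ outside the ball of radius $r$ changes $u(0,0)$ by $O(e^{-cr})$. By (H1), the covariance of $p_{-1}(0)$ decays exponentially. Its spectral density is thus real analytic, and so it vanishes identically.

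Consequently $p_{-1}(0)$ is deterministic. It is real, by (4.3) with $q=p_{-1}$. The Cauchy data of $u$ at $s=0^-$ are then real deterministic multiples of $e^{ik\cdot y}$, and they are not both zero because of the source. By unique continuation,
$$u=e^{ik\cdot y}\Phi(s)\quad\text{in }\{-f(y)<s<0\},$$
where $\Phi$ is a nonzero, real, deterministic solution of $\Phi''=(1+|k|^2)\Phi$.

The Dirichlet condition gives $\Phi(-f)=0$. The Neumann condition gives $\Phi'(-f)+i(k\cdot\nabla f)\Phi(-f)=0$, and hence $\Phi'(-f)=0$. Each of $\Phi$ and $\Phi'$ has at most one zero. So $f(0)$ is almost surely constant, contrary to the hypothesis. ∎

### 4.3 Domains satisfying (H2)

Let $\Omega$ be a convex polytope. After unfolding, a trajectory from $x$ can hit $x'$, or a face of codimension at least two, only if its direction points at one of countably many images of that point or face. These directions form a null set. The other trajectories are regular, because the number of reflections in a polyhedral angle is bounded [Si].

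Let $\partial\Omega$ be analytic with positive curvature. Near grazing incidence, chord lengths are comparable to $\alpha$, and successive values satisfy $\alpha_{j+1}=\alpha_j+O(\alpha_j^2)$. The chord lengths are therefore never summable, and every trajectory is regular, as in [Ha].

The $j$-th impact point of a trajectory from $x$ is an analytic function of $k$ on the connected set $\{|k|<\tau\}$. If it were equal to $x'$ on a set of positive measure, it would be constant. But as $|k|\to\tau$, its displacement from $x$ is a sum of $j$ short chords with almost the same direction. This displacement is nonzero and tends to zero, so it is not constant.
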